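\documentclass[12pt]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}_\theta}
\newcommand{\hm}{\widehat{\mu}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}

\title[Escape Rates for billiard flows]{Escape Rates for Sinai billiard flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}We study the flow of a finite horizon Sinai billiard on a table with a small hole. We show that the distribution of a surviving particle converges exponentially fast, at a rate which is uniform in the hole. This answers a question of Pianigiani and Yorke in continuous time. The main tool is a Dolgopyat estimate for Gibbs measures which requires neither smoothness nor a doubling property. We also obtain an asymptotic formula for the escape rate.\end{abstract}

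\section{Introduction}

Suppose that a particle moves on a chaotic billiard table in which a small hole has been cut. Pianigiani and Yorke \cite{PY} began the study of open dynamical systems by asking whether the distribution of the particle at time $t$, given that it is still on the table, converges, and whether the limit depends on the initial distribution. The theory which grew out of this question mainly concerns maps. Following Bunimovich and Yurchenko \cite{BY} and Keller and Liverani \cite{KL}, Ferguson and Pollicott \cite{FP} showed that the spectral gap of a Gibbs measure on a conformal repeller persists when a small hole is opened, and deduced a formula for the escape rate; see also \cite{PU}. For dispersing billiards, Demers, Wright and Young \cite{DWY} answered the question of Pianigiani and Yorke for the collision map. Later work on this map includes \cite{Dem,DL,Can}.

In this paper we answer the question for the flow, as it was posed, and with an exponential rate. For flows, escape rates have been studied for suspensions of shifts \cite{DK}, and exponential error terms are known when the survivor set is a basic set, as in scattering by convex obstacles \cite{St1}. To our knowledge there was no such result for a Sinai billiard with a hole. Even for the closed table the best bounds on correlations were superpolynomial \cite{Mel} and stretched exponential \cite{Ch} until Baladi, Demers and Liverani \cite{BDL} proved exponential mixing. One cannot simply perturb their result in the manner of \cite{KL,FP}. Cancellation at frequency $b$ in the flow direction takes a time of order $\log|b|$, and when $b$ is large almost all of the mass escapes during this time, however small the hole.

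Our approach is through Gibbs measures on a countable shift, and it does not use \cite{BDL}. The scheme of the main estimate is that of Dolgopyat \cite{Dol}. We measure distances by the sizes of cylinders, an idea found in the work of Stoyanov \cite{St2}. We use large deviations in place of the doubling property, for which there are precedents in \cite{TZ,LP}. The only smoothness which we need comes from the classical identity between temporal distance and area, also used in \cite{Ch}.

Let $Q$ be the complement in $\mathbb{T}^2$ of finitely many open convex scatterers. We say that $Q$ is a finite horizon Sinai table if
\begin{enumerate}
\item the scatterers have disjoint closures, and $C^3$ boundaries of positive curvature;
\item every straight line enters some scatterer.
\end{enumerate}
Let $S_t$ be the unit speed billiard flow on $Q\times S^1$, where incoming and outgoing vectors at $\partial Q$ are identified, and let $m$ be the normalised volume. An \emph{observable} is a Lipschitz function on $Q\times S^1$ which respects this identification. We write $\|\cdot\|_{\Lip}$ for the sum of the supremum norm and the Lipschitz constant.

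Fix $z\in Q$. If $z\in\partial Q$, a \emph{hole} is an open arc of $\partial Q$. Otherwise it is an open convex set whose boundary is $C^3$ with curvature at least $1$, for example a small disc. We also allow the empty hole. Let $T$ denote the first time at which the particle is in the hole $H$. The escape rate is
\begin{equation}\nonumber \rho(H)=-\lim_{t\to\infty}\frac1t\log m\{T>t\}.\end{equation}

Our main result describes the surviving mass up to an exponentially smaller error.

\begin{thm}\label{main}Let $Q$ be a finite horizon Sinai table and fix $z\in Q$. There exist $\epsilon_0,\delta,C>0$ such that for every hole $H\subset B(z,\epsilon_0)$ the escape rate $\rho=\rho(H)$ exists, and there are a probability measure $m_H$ and a non-zero finite measure $m_H^*$ for which
\begin{equation}\nonumber \left|e^{\rho t}\int_{\{T>t\}}\psi\cdot\varphi\circ S_t\,dm-m_H^*(\psi)\,m_H(\varphi)\right|\leq Ce^{-\delta t}\|\psi\|_{\Lip}\|\varphi\|_{\Lip}\end{equation}
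for all $t\geq0$, all Lipschitz $\psi$ and all observables $\varphi$. The measure $m_H$ is conditionally invariant, i.e. $\int_{\{T>t\}}\varphi\circ S_t\,dm_H=e^{-\rho t}m_H(\varphi)$. If $H\neq\emptyset$ then $0<\rho\leq C\,{\rm diam}(H)$.\end{thm}

In particular, let the initial density $\psi$ be Lipschitz with $m_H^*(\psi)>0$, which holds whenever $\psi$ is strictly positive. Then the distribution of the particle at time $t$, conditioned on survival, converges exponentially fast to $m_H$, and this limit does not depend on $\psi$.

Since the constants do not depend on the hole, we can also let the hole shrink. This gives a continuous time counterpart of the formula in \cite{FP}.

\begin{thm}\label{small}Under the same assumptions let $\epsilon={\rm diam}(H)>0$. Then
\begin{equation}\nonumber m\{T>t\}=e^{-\rho t}\left(1+O(\epsilon|\log\epsilon|)\right)\quad\text{and}\quad m_H(\varphi)=m(\varphi)+O(\epsilon|\log\epsilon|)\|\varphi\|_{\Lip},\end{equation}
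uniformly in $t\geq 0$. If $H$ is an arc of $\partial Q$ of length $|H|$, and $|Q|$ is the area of the table, then
\begin{equation}\nonumber \frac{\rho(H)}{|H|}=\frac{1}{\pi|Q|}+O(\epsilon|\log\epsilon|).\end{equation}\end{thm}

\begin{remark}The leading term is the one expected on physical grounds, see \cite{BD}. First order results for the collision map with a shrinking hole appear in \cite{Can}.\end{remark}

Section 2 contains two examples. In section 3 we prove the main estimate for transfer operators on a countable shift. Section 4 verifies its hypotheses for the horseshoe constructed in \cite{DWY}, and section 5 locates the escape rate as an isolated pole. Theorems \ref{main} and \ref{small} are proved in sections 6 and 7.

\section{Examples}

\subsection{A table with two discs}

Remove from $\mathbb{T}^2$ a disc of radius $2/5$ centred at $(0,0)$ and a disc of radius $1/5$ centred at $(1/2,1/2)$. The first disc leaves only horizontal and vertical corridors and the second closes these, so the horizon is finite. If $H_\epsilon$ is an arc of length $\epsilon$ centred at any $z\in\partial Q$, Theorem \ref{small} gives
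\begin{equation}\nonumber \lim_{\epsilon\to0}\frac{\rho(H_\epsilon)}{\epsilon}=\frac{5}{\pi(5-\pi)}.\end{equation}
This includes the points $z$ on the period two orbit along the diagonal. In contrast with \cite{BY,FP} periodicity has no effect, since the hole absorbs particles arriving from every direction.

\subsection{The closed table}

Let $H=\emptyset$, so that $\rho=0$. Taking $\varphi=1$ and then $\psi=1$ in Theorem \ref{main} shows that $m_H^*(\psi)=m(\psi)$ and $m_H(\varphi)=m(\varphi)$. Hence
\begin{equation}\nonumber \left|\int\psi\cdot\varphi\circ S_t\,dm-m(\psi)m(\varphi)\right|\leq Ce^{-\delta t}\|\psi\|_{\Lip}\|\varphi\|_{\Lip},\end{equation}
and we have a new proof of the exponential mixing theorem of \cite{BDL}.

\section{Spectral properties of the transfer operator}

We begin with some notation. The letters $C$ and $c$ denote positive constants which need not be the same at each occurrence. In this section they depend only on the numbers $C_0\geq1$, $\theta\in(0,1)$ and $\kappa,b_0>0$ appearing below.

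Let $\A$ be a countable alphabet and let $\sigma$ be the shift on $\Sigma^+=\A^{\mathbb{N}}$. We write $[w]$ for the cylinder given by a word $w$, and $x\wedge x'$ for the longest common initial word of $x,x'\in\Sigma^+$. Let $\F$ be the space of functions $h:\Sigma^+\to\mathbb{C}$ for which
\begin{equation}\nonumber \|h\|_\theta=\|h\|_\infty+\sup_{x\neq x'}\theta^{-|x\wedge x'|}|h(x)-h(x')|<\infty.\end{equation}
Fix a subset $\A_0\subset\A$. The remaining letters represent the hole.

\begin{prop}[Ruelle]\label{ruelle}Let $k_a:\Sigma^+\to(0,\infty)$, $a\in\A_0$, satisfy $C_0^{-1}\leq\sum_ak_a\leq C_0$ and $k_a(x)\leq \exp(C_0\theta^{|x\wedge x'|})k_a(x')$. Put $\mathcal{M}h(x)=\sum_{a\in\A_0}k_a(x)h(ax)$. There exist $\lambda>0$, a positive function $g$ with $\|\log g\|_\theta\leq C$, and a probability measure $\nu$ on $\A_0^{\mathbb{N}}$ such that $\mathcal{M}g=\lambda g$, $\mathcal{M}^*\nu=\lambda\nu$ and
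\begin{equation}\nonumber \|\lambda^{-n}\mathcal{M}^nh-\nu(h)g\|_\theta\leq Ce^{-cn}\|h\|_\theta.\end{equation}\end{prop}

This is standard when $\A_0=\A$, see \cite{MU}. The proof by cones \cite{Liv} applies unchanged in general, and gives the uniformity of the constants. Indeed, $\mathcal{M}$ maps the cone of positive functions whose logarithms have Lipschitz constant at most $A$ into the cone with constant $\theta A+C_0$.

\subsection{High frequencies}

Suppose that we are given a size $\ell(w)>0$ for each word, a roof function $r:\Sigma^+\to\mathbb{R}$, and weights $q_a:\Sigma^+\to(0,1]$ for $a\in\A_0$. Write $r^n=\sum_{j<n}r\circ\sigma^j$ and $r_w(x)=r^{|w|}(wx)$. We require the following conditions, for all words $u,v,w$.
\begin{enumerate}
\item[(A1)] $\ell(\emptyset)=1$, $\ell(vw)\leq\ell(v)$, $\ell(w)\leq C_0\theta^{|w|}$ and $C_0^{-1}\leq\ell(vw)/(\ell(v)\ell(w))\leq C_0$.
\item[(A2)] $|r_w(x)-r_w(x')|\leq C_0\ell(x\wedge x')$.
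\item[(A3)] There are fixed words $\alpha_1,\alpha_2,\beta_1,\beta_2\in\A_0^3$ such that for all $x_1\in[v\beta_1]$ and $x_2\in[v\beta_2]$
\begin{equation}\nonumber |r_{u\alpha_1}(x_1)-r_{u\alpha_1}(x_2)-r_{u\alpha_2}(x_1)+r_{u\alpha_2}(x_2)|\geq C_0^{-1}\ell(v).\end{equation}
\item[(A4)] $\sum_aq_a=1$, $q_a(x)\leq\exp(C_0\theta^{|x\wedge x'|})q_a(x')$ and $\sum_a\|q_a\|_\infty\ell(a)^{-\kappa}\leq C_0$. Also $q_a\geq C_0^{-1}$ for the letters $a$ which occur in $\alpha_1,\alpha_2,\beta_1,\beta_2$.
\end{enumerate}
For $b\in\mathbb{R}$ we define
\begin{equation}\nonumber \PP_bh(x)=\sum_{a\in\A_0}q_a(x)e^{-ibr(ax)}h(ax),\qquad\PP=\PP_0.\end{equation}
Then $\PP_b^nh(x)=\sum_{w\in\A_0^n}q_w(x)e^{-ibr_w(x)}h(wx)$, where $q_w(x)\leq\exp(C\theta^{|x\wedge x'|})q_w(x')$. Let $\nu$ be the $\sigma$-invariant Gibbs measure with $\PP^*\nu=\nu$. Since $\nu[wv]=\int_{[v]}q_w\,d\nu$, we have
\begin{equation}\label{next}\nu[w\beta_i]\geq c\,\nu[w]\quad\text{for every word }w\text{ and }i=1,2.\end{equation}

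\begin{thm}\label{dolg}Assume (A1)--(A4) and let $b_0>0$. There exist $C,K,\gamma>0$, depending only on $C_0,\theta,\kappa,b_0$, such that for all $|b|\geq b_0$, $n\geq0$ and $h\in\F$
\begin{equation}\nonumber \|\PP_b^nh\|_\infty\leq C(1+|b|)^Ke^{-\gamma n}\|h\|_\theta.\end{equation}\end{thm}

The proof uses three parameters $\Delta$, $N$ and $\eta$, which are chosen in this order and independently of $b$. Let $c_1=\min\{b_0/2,1/(2C_0)\}$. We call a word $v$ \emph{balanced} if
\begin{equation}\nonumber c_1/\Delta\leq|b|\ell(v)\leq c_1.\end{equation}
Given $x=x_0x_1\cdots$, we say that $j$ is \emph{matched} if $x_k\cdots x_{j-1}$ is balanced for some $k$ with $N\leq k<j$. A single letter may be very small, so not every $j$ is matched. Our first lemma shows that most are.

\begin{lemma}\label{count}We can choose $\Delta$ so that the following holds for every $N$ and all $n\geq C(N+\log(2+|b|))$. Outside a set of $\nu$-measure $e^{-cn}$, at most $n/5$ of the integers $1\leq j\leq n$ are unmatched.\end{lemma}

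\begin{proof}By (A1), if $j\geq j_0:=N+C\log(2+|b|)$ then $|b|\ell(x_N\cdots x_{j-1})\leq c_1$. Let $k$ be the largest index with $|b|\ell(x_k\cdots x_{j-1})\leq c_1$. As $|b|>c_1$ we have $N\leq k<j$, and
\begin{equation}\label{window} c_1<|b|\ell(x_{k+1}\cdots x_{j-1})\leq C_0c_1/\ell(x_k).\end{equation}
The first inequality gives $|b|\ell(x_k\cdots x_{j-1})\geq c_1\ell(x_k)/C_0$. Thus $j$ is matched unless $\ell(x_k)<C_0/\Delta$. For a given $k$, (A1) shows that (\ref{window}) holds for at most $C_1(1+|\log\ell(x_k)|)$ values of $j$, where $C_1=C_1(C_0,\theta)$. So the number of unmatched $j\leq n$ is at most $j_0+\sum_{k<n}Y(x_k)$, where
\begin{equation}\nonumber Y(a)=\begin{cases}C_1(1+|\log\ell(a)|)&\text{if }\ell(a)<C_0/\Delta,\\0&\text{otherwise.}\end{cases}\end{equation}
Put $t=\kappa/(2C_1)$. By (A4), if $\Delta$ is large then
\begin{equation}\nonumber \sum_aq_a(x)e^{tY(a)}\leq1+e^{\kappa/2}C_0(C_0/\Delta)^{\kappa/2}\leq e^{t/20}\end{equation}
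for all $x$. Using $\PP^*\nu=\nu$ a total of $n$ times, we get $\int\exp(t\sum_{k<n}Y(x_k))\,d\nu\leq e^{tn/20}$. Hence $\sum_{k<n}Y(x_k)\leq n/10$ outside a set of measure $e^{-tn/20}$. It remains to take $n\geq10j_0$.\end{proof}

\subsection{A majorant}

Fix $h$ with $\|h\|_\theta\leq1$ and let $h_n=\PP_b^nh$. Let $0<\eta\leq1/(2N)$. We define $G_0=1$ and $G_n=\chi_n\PP G_{n-1}$, where
\begin{equation}\nonumber \chi_n(x)=\begin{cases}1-\eta&\text{if }|h_n(x)|^2\leq(1-\eta)\PP G_{n-1}(x),\\1&\text{otherwise.}\end{cases}\end{equation}
Since $|h_n|^2\leq\PP|h_{n-1}|^2$, induction gives
\begin{equation}\label{major}|h_n|^2\leq G_n\leq1\quad\text{and}\quad G_n\geq(1-\eta)^j\PP^jG_{n-j}\quad(0\leq j\leq n).\end{equation}
No regularity of $G_n$ will be needed. The regularity of $h_n$ is measured using
\begin{equation}\nonumber d(x,x')=|b|\ell(x\wedge x')+\theta^{|x\wedge x'|}.\end{equation}
By (A1) we have $d(wx,wx')\leq C\theta^{|w|}d(x,x')$.

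\begin{lemma}\label{reg}There is a constant $A=A(C_0,\theta)$ such that if $A\theta^N\leq1$ then for all $n$
\begin{equation}\label{lip}|h_n(x)-h_n(x')|\leq A\,d(x,x')\left(\sqrt{G_n(x)}+\sqrt{G_n(x')}\right).\end{equation}\end{lemma}

\begin{proof}Let $1\leq j\leq N$ and suppose that (\ref{lip}) holds at time $n-j$ with a constant $A'$. For $w\in\A_0^j$, (A2) and (A4) give
\begin{equation}\nonumber |q_w(x)e^{-ibr_w(x)}-q_w(x')e^{-ibr_w(x')}|\leq Cq_w(x')d(x,x')\quad\text{and}\quad q_w(x)\leq Cq_w(x').\end{equation}
Therefore
\begin{align*}|h_n(x)-h_n(x')|&\leq\sum_wq_w(x)|h_{n-j}(wx)-h_{n-j}(wx')|+Cd(x,x')\sum_wq_w(x')|h_{n-j}(wx')|\\
&\leq C(1+A'\theta^j)\,d(x,x')\left(\PP^j\sqrt{G_{n-j}}(x)+\PP^j\sqrt{G_{n-j}}(x')\right).\end{align*}
By the Cauchy--Schwarz inequality and (\ref{major}) we have $\PP^j\sqrt{G_{n-j}}\leq\sqrt{2G_n}$. So (\ref{lip}) holds at time $n$ with the constant $C_2(1+A'\theta^j)$, where $C_2=C_2(C_0,\theta)\geq1$. At time $0$ it holds with the constant $1$. Taking $A=2C_2$ we obtain (\ref{lip}) for $n\leq N$, and then for all $n$ by induction in steps of length $N$.\end{proof}

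\begin{lemma}\label{cancel}We can choose $N$ and $\eta$ so that for every $n\geq N$ and every balanced word $v$, the function $\chi_n$ equals $1-\eta$ throughout at least one of $[v\beta_1]$ and $[v\beta_2]$.\end{lemma}

\begin{proof}Suppose instead that $\chi_n(x_i)=1$ for some $x_i\in[v\beta_i]$, $i=1,2$. Write $G=G_{n-N}$, $\tilde h=h_{n-N}$, and
\begin{equation}\nonumber g_i=\PP^NG(x_i),\qquad Z_{w,i}=e^{-ibr_w(x_i)}\tilde h(wx_i)\quad(w\in\A_0^N).\end{equation}
By the definition of $\chi_n$ and (\ref{major}) we have $|h_n(x_i)|^2>(1-N\eta)g_i$. As $h_n(x_i)$ is the mean of the $Z_{w,i}$ for the weights $q_w(x_i)$, it follows that
\begin{equation}\nonumber \sum_wq_w(x_i)\Big(|Z_{w,i}-h_n(x_i)|^2+G(wx_i)-|Z_{w,i}|^2\Big)=g_i-|h_n(x_i)|^2<N\eta g_i.\end{equation}
Here $G(wx_i)\geq|Z_{w,i}|^2$, so every term is non-negative.

Let $u$ consist of $N-3$ copies of the first letter of $\alpha_1$, and let $w$ be either $u\alpha_1$ or $u\alpha_2$. Then $q_w\geq C_0^{-N}$. Put $\varepsilon^2=N\eta C_0^N$ and assume that $\varepsilon\leq1/10$. We obtain
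\begin{equation}\nonumber |Z_{w,i}-h_n(x_i)|\leq\varepsilon\sqrt{g_i}\quad\text{and}\quad G(wx_i)\leq|Z_{w,i}|^2+\varepsilon^2g_i.\end{equation}
The first inequality shows that $|Z_{w,i}|\geq\sqrt{g_i}/2$ and that, modulo $2\pi$,
\begin{equation}\label{arg1}br_w(x_i)=\arg\tilde h(wx_i)-\arg h_n(x_i)+O(\varepsilon).\end{equation}
The second then gives $G(wx_i)\leq4|\tilde h(wx_i)|^2$. Since $v$ is balanced, $d(x_1,x_2)\leq2$, and so Lemma \ref{reg} yields
\begin{equation}\nonumber |\tilde h(wx_1)-\tilde h(wx_2)|\leq C\theta^N\big(|\tilde h(wx_1)|+|\tilde h(wx_2)|\big).\end{equation}
Thus $\arg\tilde h(wx_1)=\arg\tilde h(wx_2)+O(\theta^N)$. Let $E$ be the alternating sum in (A3). Summing the four relations (\ref{arg1}) with the corresponding signs, we find that $bE$ lies within $C(\varepsilon+\theta^N)$ of $2\pi\mathbb{Z}$. On the other hand, (A2) and (A3) give
\begin{equation}\nonumber c_1/(C_0\Delta)\leq|bE|\leq2C_0c_1\leq1.\end{equation}
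This is a contradiction if we choose $N$ large and then $\eta$ small.\end{proof}

We now prove Theorem \ref{dolg}.

\begin{proof}From the definition of $G_n$ and the identity $\int h'\,\PP h''\,d\nu=\int h'\circ\sigma\cdot h''\,d\nu$ we have
\begin{equation}\label{product}\int|h_n|^2d\nu\leq\int G_n\,d\nu=\int\prod_{k=1}^n\chi_k(\sigma^kx)\,d\nu(x).\end{equation}
We reveal the letters of $x$ from left to right, and consider the multiples $j$ of $3$ with $1\leq j\leq n$. Let $M_j=1$ if $j$ is matched and $M_j=0$ otherwise. If $M_j=1$, let $k(j)$ be the largest $k$ with $N\leq k<j$ for which $v=x_k\cdots x_{j-1}$ is balanced. Lemma \ref{cancel} provides $\beta\in\{\beta_1,\beta_2\}$, determined by $x_0\cdots x_{j-1}$, such that $\chi_{k(j)}=1-\eta$ on $[v\beta]$. Put $X_j=1$ if $M_j=1$ and $x_jx_{j+1}x_{j+2}=\beta$, and put $X_j=0$ otherwise.

If $X_j=1$ then the factor with index $k(j)$ in (\ref{product}) equals $1-\eta$. By (A1), each $k$ equals $k(j)$ for at most $C$ values of $j$. Hence the product is at most $(1-\eta)^{c\sum_jX_j}$.

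By (\ref{next}) there is $c_2>0$ such that the conditional expectation of $e^{c_2M_j-X_j}$, given $x_0\cdots x_{j-1}$, is at most $1$. Therefore $\int\exp\sum_j(c_2M_j-X_j)\,d\nu\leq1$, and
\begin{equation}\nonumber \nu\Big\{\sum_jM_j\geq n/10\ \text{ and }\ \sum_jX_j\leq c_2n/20\Big\}\leq e^{-c_2n/20}.\end{equation}
Let $n\geq C\log(2+|b|)$, with $C$ large. By Lemma \ref{count} we have $\sum_jM_j\geq n/3-1-n/5\geq n/10$ outside a set of measure $e^{-cn}$. We conclude that $\int|h_n|^2d\nu\leq Ce^{-cn}$.

Finally, (\ref{major}) and Lemma \ref{reg} give $\||h_n|^2\|_\theta\leq C(1+|b|)$. Applying Proposition \ref{ruelle} to $\PP$, we get
\begin{equation}\nonumber |h_{2n}|^2\leq\PP^n|h_n|^2\leq\int|h_n|^2d\nu+C(1+|b|)e^{-cn}\leq C(1+|b|)e^{-cn}\end{equation}
everywhere on $\Sigma^+$. The sequence $\|h_n\|_\infty$ is non-increasing and bounded by $1$. This deals with odd $n$ and, after increasing $K$, with $n\leq C\log(2+|b|)$.\end{proof}

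\section{A symbolic model for the open billiard}

From now on constants depend only on $Q$ and $z$, and not on the hole. We write $\asymp$ for equality up to such a constant factor.

Let $M=\partial Q\times[-\pi/2,\pi/2]$, with arc length $\xi$ and angle $\vartheta$ as coordinates. Let $f:M\to M$ be the collision map and $\tau\in[\tau_{\min},\tau_{\max}]$ the free flight time. The map $f$ preserves $d\mu=\cos\vartheta\,d\xi\,d\vartheta/(2|\partial Q|)$, the measure $m$ is the normalised suspension of $\mu$, and $\int\tau\,d\mu=\pi|Q|/|\partial Q|$. We use the following standard facts \cite[Chapters 4 and 5]{CM}.
\begin{enumerate}
\item[(B1)] Unstable curves are increasing curves of bounded curvature whose slopes lie in a fixed compact subinterval of $(0,\infty)$. This class is preserved by $f$, and $f^n$ expands its members at a uniform exponential rate. Stable curves are decreasing, and have the same properties for $f^{-1}$.
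\item[(B2)] $M$ is divided into horizontal homogeneity strips, indexed by $k\geq1$, on which $\cos\vartheta\asymp k^{-2}$. The image of an unstable curve has at most $C$ smooth pieces in the strips of index $k$, and $f$ expands their preimages by a factor of at least $ck^2$. A curve is homogeneous if it lies in a single strip.
\item[(B3)] The singularity set of $f^n$, enlarged by the preimages of the boundaries of the strips up to time $n$, consists of curves which can be continued within this set until they reach the boundary of a strip.
\item[(B4)] If $W,fW,\ldots,f^nW$ are homogeneous unstable curves, then the expansion of $f^n$ along $W$ varies by at most a factor $C$. The expansions of $f^n$ along unstable curves at two points of the same homogeneous stable manifold also agree up to a factor $C$.
\end{enumerate}
Here a stable (resp. unstable) manifold is called homogeneous if all of its forward (resp. backward) images are homogeneous curves.

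Let $\widetilde H\subset M$ be the set of collisions for which the preceding flight, including its endpoint, meets $H$. Then $\mu(\widetilde H)\leq C\epsilon$, where $\epsilon={\rm diam}(H)$. We quote the horseshoe of Young \cite{You}, in the version adapted to holes which is constructed in \cite{DWY}.

\begin{prop}[Young; Demers, Wright, Young]\label{horseshoe}There exist $\epsilon_0,\gamma_0>0$ and $\theta\in(0,1)$ such that for each hole $H\subset B(z,\epsilon_0)$ there is a compact set $\Lambda\subset M$ with the following properties.
\begin{enumerate}
\item $\Lambda$ is the intersection of a family of homogeneous local stable manifolds with a family of homogeneous local unstable manifolds, called leaves. Each stable leaf meets each unstable leaf once, and $\Lambda$ meets each unstable leaf in a set of positive length.
\item Up to zero length on unstable leaves, $\Lambda$ is partitioned into sets $\Lambda_a$, $a\in\A$, each cut out by a subfamily of the stable leaves. There are integers $R_a\geq1$ such that $f^{R_a}$ maps each stable leaf of $\Lambda_a$ into a stable leaf. It also maps an arc of each unstable leaf $W$ onto an unstable leaf $W'$, taking $\Lambda_a\cap W$ onto $\Lambda\cap W'$.
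\item Let $\pi:\Sigma=\A^{\mathbb{Z}}\to\Lambda$ be the resulting coding, so that $\pi\sigma\omega=f^{R_{\omega_0}}\pi\omega$. There is a $\sigma$-invariant probability measure $\hm$ on $\Sigma$ with
\begin{equation}\nonumber \sum_{a\in\A}\sum_{0\leq j<R_a}f^j_*\pi_*(\hm|_{[a]})=\overline R\,\mu,\quad\text{where }\overline R=\int R_{\omega_0}\,d\hm.\end{equation}
The conditional probability $p_a(x)$ that $\omega_{-1}=a$, given $x=\omega_0\omega_1\cdots$, satisfies $p_a(x)\leq\exp(C\theta^{|x\wedge x'|})p_a(x')$. If $R_w$ is the total return time of a word $w$, then the unstable expansion of $f^{R_w}$ at points with itinerary $w$ is $\asymp1/\hm[w]$.
\item $\hm\{R_{\omega_0}\geq n\}\leq Ce^{-\gamma_0n}$.
\item For each $a$ and $0\leq j\leq R_a$, the set $f^j\Lambda_a$ is either contained in $\widetilde H$ or disjoint from it.
\end{enumerate}\end{prop}

We shall decrease $\epsilon_0$ and increase $\theta$ finitely many times. Put $\ell(w)=\hm[w]$. Then $p_a\asymp\ell(a)$, and (A1) holds by (3) and (B1). Let $\A_0$ be the set of those $a$ for which $f^j\Lambda_a\cap\widetilde H=\emptyset$ for $1\leq j\leq R_a$. By (3), (4) and (5),
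\begin{equation}\label{killed}\sum_{a\notin\A_0}\ell(a)\leq\overline R\,\mu(\widetilde H)\leq C\epsilon.\end{equation}

We write $\omega=(y,x)$, where $y=\cdots\omega_{-2}\omega_{-1}$ is the past and $x$ is the future. Thus $\pi(y,x)$ is the intersection of an unstable leaf $W^u(y)$ with a stable leaf $W^s(x)$. Let $D$ be the solid rectangle bounded by the four extreme leaves of $\Lambda$. We trim all leaves to $D$. For a word $w$, let $D_w\subset D$ be the solid rectangle between the two extreme stable leaves with itinerary $w$.

\begin{lemma}\label{area}For every word $w$:
\begin{enumerate}
\item $f^{R_w}$ maps $D_w$ diffeomorphically onto the part of $D$ between two unstable leaves;
\item $\mu(D_w)\leq C\ell(w)$;
\item if $w'\neq w$ and $R_{w'}=R_w$, then $D_w\cap D_{w'}=\emptyset$.
\end{enumerate}\end{lemma}

\begin{proof}Let $n=R_w$. The stable sides of $D_w$ are homogeneous stable manifolds, and its unstable sides are the preimages under $f^n$ of unstable leaves. So $\partial D_w$ misses the enlarged singularity set of $f^n$, and by (B3) so does $D_w$. This proves (1). It also shows that each of $D_w,\ldots,f^nD_w$ lies in a single strip.

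For (2), consider parallel straight lines with an unstable slope. By (B4) the unstable sides of $D_w$ have length at most $C\ell(w)$, so the lines which meet them cover an area of at most $C\ell(w)$. Any other line which meets $D_w$ does so in a segment $W$ joining the two stable sides. By (B4), applied along $W$ and then along a stable side, $f^n$ expands $W$ by a factor $\asymp1/\ell(w)$. The unstable curve $f^nW$ has bounded length, so $|W|\leq C\ell(w)$. Integrating over the lines proves (2).

Suppose in (3) that $D_w$ and $D_{w'}$ meet. Then so do the arcs which they cut out on an unstable leaf $W$. The images of these arcs under $f^n$ are unstable leaves which meet, and hence coincide. Thus the itineraries $w$ and $w'$ determine the same subset of $\Lambda\cap W$. Neither word is an initial word of the other, so this contradicts Proposition \ref{horseshoe}(2).\end{proof}

\begin{lemma}\label{moment}Let $Z(a)=e^{\gamma_0R_a/2}$. There is $\kappa>0$ such that $\sum_a\ell(a)^{1-\kappa}Z(a)\leq C$. Moreover, if $\epsilon_0$ is small then $\A_0$ contains two distinct letters $a_1,a_2$ with $\ell(a_i)\geq c$.\end{lemma}

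\begin{proof}Fix an unstable leaf $W$ and iterate it $n$ times, cutting at singularities and at the boundaries of the strips. By (B2), the sum over the resulting pieces of the least expansion, raised to the power $-3/4$, is at most $(C\sum_kk^{-3/2})^n$. The letters $a$ with $R_a=n$ give distinct unstable leaves inside these pieces, and by (B1) each piece crosses $D$ at most $C$ times. Hence $\sum_{R_a=n}\ell(a)^{3/4}\leq C^n$. By H\"older's inequality and Proposition \ref{horseshoe}(4),
\begin{equation}\nonumber \sum_{R_a=n}\ell(a)^{1-\kappa}\leq(Ce^{-\gamma_0n})^{1-4\kappa}C^{4\kappa n}\leq Ce^{-3\gamma_0n/4}\end{equation}
if $\kappa$ is small. This proves the first claim.

By invariance $1-n(1-\ell(a))\leq\ell(a^n)\leq C\theta^n$, so there is $c_3>0$ with $\ell(a)\leq1-c_3$ for all $a$. The letters with $\ell(a)<c$ have total measure at most $Cc^\kappa$. So by (\ref{killed}), if $c$ and $\epsilon_0$ are small, the letters of $\A_0$ with $\ell(a)\geq c$ have total measure greater than $1-c_3$. There are therefore at least two of them.\end{proof}

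\subsection{The roof function}

Let $\tau^n=\sum_{j<n}\tau\circ f^j$, and let $\tilde r(\omega)=\tau^{R_{\omega_0}}(\pi\omega)$ be the flow time of the excursion from $\pi\omega$ to $\pi\sigma\omega$. Let $\varpi=\pm\sin\vartheta\,d\xi$ be the $1$-form on $M$ given by the tangential component of the velocity. The first variation formula for the length of a segment says that $d\tau=f^*\varpi-\varpi$. So if $f^n$ is smooth on an arc $I$ from $P$ to $P'$, then
\begin{equation}\label{variation}\tau^n(P')-\tau^n(P)=\int_{f^nI}\varpi-\int_I\varpi.\end{equation}

\begin{prop}\label{roof}We have $\tilde r=r+\zeta\circ\sigma-\zeta$, where $r$ depends only on the future and satisfies (A2) and (A3), with $\alpha_i,\beta_i$ made from the letters $a_1,a_2$. The function $\zeta$ satisfies $|\zeta|\leq C$, and $|\zeta(\omega)-\zeta(\omega')|\leq C\theta^k$ whenever $\omega_i=\omega'_i$ for $|i|\leq k$.\end{prop}

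\begin{proof}Let $\mathcal{I}(y,y';x,x')$ be the integral of $\varpi$ around the loop of leaves through the points $\pi(y,x)$, $\pi(y,x')$, $\pi(y',x')$, $\pi(y',x)$, in this order. By Stokes' theorem, $|\mathcal{I}|$ is $2|\partial Q|$ times the $\mu$-measure of the enclosed quadrilateral. This quadrilateral lies in $D_{x\wedge x'}$, so Lemma \ref{area} gives
\begin{equation}\label{upper}|\mathcal{I}(y,y';x,x')|\leq C\ell(x\wedge x').\end{equation}

Fix $(y^0,x^0)\in\Sigma$. Let $\zeta(y,x)$ be the integral of $\varpi$ from $\pi(y^0,x^0)$ along $W^u(y^0)$ to $\pi(y^0,x)$, and then along $W^s(x)$ to $\pi(y,x)$. Changing $y$ changes $\zeta$ by an integral along a stable arc. Changing $x$ changes it by an integral along an unstable arc together with a term (\ref{upper}). The bounds on $\zeta$ follow from (B1).

Put $r=\tilde r-\zeta\circ\sigma+\zeta$. Applying (\ref{variation}) to an arc of $W^s(x)$ shows that $r(y,x)$ does not depend on $y$. Applying it to the arc of $W^u(y^0)$ from $\pi(y^0,wx)$ to $\pi(y^0,wx')$, with $n=R_w$, gives
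\begin{equation}\nonumber r_w(x')-r_w(x)=\mathcal{I}(y^0w,y^0;x,x').\end{equation}
Together with (\ref{upper}) this proves (A2). It also shows that the alternating sum in (A3) equals $\pm\mathcal{I}(y^0u\alpha_1,y^0u\alpha_2;x_1,x_2)$.

The words $a_1a_1a_2$, $a_1a_2a_1$ and $a_2a_1a_1$ have the same total return time $n$. By Lemma \ref{area} their rectangles are disjoint, and hence so are the images of these under $f^n$. Label the three words $\beta_1,\beta_2,\beta_3$ so that $D_{\beta_3}$ lies between the other two rectangles. Label them again as $\alpha_1,\alpha_2,\alpha_3$ so that $f^nD_{\alpha_3}$ lies between the other two images.

For any word $v$, the homeomorphism $f^{R_v}$ on $D_v$ takes stable leaves into stable leaves. So $D_{v\beta_3}$ lies between $D_{v\beta_1}$ and $D_{v\beta_2}$. It follows that the quadrilateral defining $\mathcal{I}(y^0u\alpha_1,y^0u\alpha_2;x_1,x_2)$ contains $\pi(y,x)$ whenever $y$ ends with $\alpha_3$ and $x$ begins with $v\beta_3$. Since $\pi_*\hm\leq\overline R\mu$, the $\mu$-measure of this quadrilateral is at least $\ell(\alpha_3v\beta_3)/\overline R\geq c\,\ell(v)$. This proves (A3).\end{proof}

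\section{The escape rate as a pole}

Let $\gamma_1=\gamma_0/(4\tau_{\max})$. For $-\gamma_1\leq\re s\leq1$ we define the open transfer operator
\begin{equation}\nonumber \LL_sh(x)=\sum_{a\in\A_0}p_a(x)e^{-sr(ax)}h(ax).\end{equation}
By Proposition \ref{roof} we have $r^n\geq n\tau_{\min}-C$ and $r(ax)\leq\tau_{\max}R_a+C$. Together with (A2) and Lemma \ref{moment}, this shows that $\LL_s$ is an analytic family of operators on $\F$ with $\|\LL_s\|\leq C(1+|s|)$. For real $t$, Proposition \ref{ruelle} applies to $\LL_t$ with uniform constants. We denote its eigenvalue, eigenfunction and eigenmeasure by $\lambda(t)$, $g_t$ and $\nu_t$. Then
\begin{equation}\label{monotone}\|\LL_s^n h\|_\infty\leq C\lambda(\re s)^n\|h\|_\infty\quad\text{and}\quad\lambda(t+t')\leq e^{-t'\tau_{\min}}\lambda(t)\quad(t'\geq0).\end{equation}

By (\ref{killed}) we have $1-C\epsilon\leq\lambda(0)\leq1$. If $H\neq\emptyset$ then $\A_0\neq\A$, and so $\lambda(0)<1$. Hence, if $\epsilon_0$ is small, there is a unique $\rho$ with
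\begin{equation}\label{rho}\lambda(-\rho)=1,\qquad0\leq\rho\leq C\epsilon\leq\gamma_1/2,\end{equation}
and $\rho>0$ unless $H$ is empty. We shall see that $\rho$ is the escape rate. Write $g=g_{-\rho}$, and note that $\lambda'(-\rho)\leq-\tau_{\min}$.

\begin{prop}\label{resolvent}There exist $K>0$ and $0<\delta<\gamma_1/2$, with $\lambda(-\rho-\delta)\leq\theta^{-1/2}$, such that the following holds. For $h\in\F$, the series $\mathcal{R}_sh=\sum_{n\geq0}\LL_s^nh$ extends from $\re s>-\rho$ to a meromorphic family of bounded functions on the strip $|\re s+\rho|\leq\delta$, and there
\begin{equation}\nonumber \left\|\mathcal{R}_sh-\frac{\nu_{-\rho}(h)\,g}{|\lambda'(-\rho)|(s+\rho)}\right\|_\infty\leq C(1+|s|)^K\|h\|_\theta.\end{equation}\end{prop}

\begin{proof}By Proposition \ref{ruelle} and analytic perturbation theory there is $b_0>0$, independent of $H$, such that for $|s+\rho|\leq2b_0$ we have $\LL_s^n=\lambda(s)^nE_s+N_s^n$ for $n\geq1$. Here $\lambda(s)$ and the rank one projection $E_s$ are analytic and uniformly bounded, $\|N_s^n\|\leq Ce^{-cn}$, and $|1-\lambda(s)|\geq c|s+\rho|$. Summing over $n$ proves the result in this disc.

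Now let $s=t+ib$ with $|b|\geq b_0$, and put
\begin{equation}\nonumber q_a(x)=\frac{p_a(x)e^{-tr(ax)}g_t(ax)}{\lambda(t)g_t(x)}\qquad(a\in\A_0).\end{equation}
We have $q_a\leq C\ell(a)Z(a)$. Also $q_{a_i}\geq c$, because $\ell(a_i)\geq c$ forces $R_{a_i}\leq C$. So by Lemma \ref{moment} these weights satisfy (A4), uniformly in $t$ and $H$. Since $\LL_s^nh=\lambda(t)^ng_t\PP_b^n(h/g_t)$, Theorem \ref{dolg} gives
\begin{equation}\nonumber \|\LL_s^nh\|_\infty\leq C(1+|b|)^K\lambda(t)^ne^{-\gamma n}\|h\|_\theta.\end{equation}
Choose $\delta<\min\{b_0,\gamma_1/2\}$ with $\lambda(-\rho-\delta)\leq\min\{e^{\gamma/2},\theta^{-1/2}\}$. The series then converges, with the required bound, in the part of the strip where $|b|\geq b_0$. The rest of the strip lies inside the disc.\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\psi$ be Lipschitz and let $\varphi$ be an observable, both of norm at most $4$. Put
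\begin{equation}\nonumber \Gamma(t)=\int_{\{T>t\}}\psi\cdot\varphi\circ S_t\,dm,\qquad\widehat\Gamma(s)=\int_0^\infty e^{-st}\Gamma(t)\,dt.\end{equation}
We first express $\widehat\Gamma$ in terms of $\mathcal{R}_s$, and then invert the Laplace transform. Throughout, $s$ lies in the strip of Proposition \ref{resolvent}.

By Proposition \ref{horseshoe}(3), $m$ is the image of $d\hm\,du/\overline r$ under the map $(\omega,u)\mapsto S_u\pi\omega$, where $0\leq u<\tilde r(\omega)$ and $\overline r=\int\tilde r\,d\hm\asymp1$. If $\omega_0\notin\A_0$, let $t^-(\omega)$ and $t^+(\omega)$ be the infimum and supremum of the times in $(0,\tilde r(\omega)]$ at which the orbit of $\pi\omega$ is in $H$. If $\omega_0\in\A_0$, let $t^-(\omega)=\tilde r(\omega)$ and $t^+(\omega)=0$. Define
\begin{align*}\Phi_s(\omega)&=e^{-s\zeta(\omega)}\int_0^{t^-(\omega)}e^{-su}\varphi(S_u\pi\omega)\,du,\\
\Psi_s(\sigma\omega)&=e^{s\zeta(\sigma\omega)}\int_{t^+(\omega)}^{\tilde r(\omega)}e^{-s(\tilde r(\omega)-u)}\psi(S_u\pi\omega)\,du.\end{align*}

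\begin{lemma}\label{holder}We have $|\Phi_s(\omega)|\leq CZ(\omega_0)$. If $k\geq1$ and $\omega_i=\omega'_i$ for $|i|\leq k$, then
\begin{equation}\nonumber |\Phi_s(\omega)-\Phi_s(\omega')|\leq C(1+|s|)\theta^kZ(\omega_0).\end{equation}
The same bounds hold for $\Psi_s$, with $Z(\omega_{-1})$ in place of $Z(\omega_0)$.\end{lemma}

\begin{proof}Let $R=R_{\omega_0}$. In the range of integration $|e^{-su}|\leq e^{\gamma_0R/4}$, which gives the first bound. Join $\pi\omega$ to $\pi\omega'$ by a stable arc and an unstable arc. By (B1), their images under $f^j$, $0\leq j\leq R$, have length at most $C\theta^{2k}$, provided that $\theta$ was chosen close enough to $1$. By (\ref{variation}) the $j$th collision times of the two orbits also differ by at most $C\theta^{2k}$. So the two orbits are $C\theta^{2k}$-close in $Q\times S^1$, outside a set of times of measure $CR\theta^{2k}$.

By Proposition \ref{horseshoe}(5), the two orbits meet $H$ during the same flights. If $H$ is an arc then $t^\pm$ are collision times. Suppose that $H$ is convex. By the finite horizon condition, no flight passes very close to two different lifts of $z$ to the plane. Hence nearby flights which meet $H$ meet the same lift. If two points of $\partial H$ are at distance $d$, then by the curvature bound their midpoint is at distance at least $cd^2$ from $\partial H$. It follows that the points at which a line enters and leaves $H$ are uniformly $\frac12$-H\"older functions of the line.

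In both cases $|t^\pm(\omega)-t^\pm(\omega')|\leq C\theta^k$. Combining these estimates with the bounds on $\zeta$ proves the claim for $\Phi_s$. The proof for $\Psi_s$ is the same.\end{proof}

Let $1_n$ be the indicator of the event that $\omega_0,\ldots,\omega_{n-1}\in\A_0$. Since $\LL_{-\rho}g=g$, the formula
\begin{equation}\label{limit}\int F\,d\hm_H=\int g\,1_je^{\rho r^j}F\circ\sigma^j\,d\hm,\end{equation}
for bounded $F$ depending on the coordinates $\omega_i$ with $i\geq-j$, is consistent in $j$. It defines a finite measure $\hm_H$ on $\Sigma$. The marginal of $\hm_H$ on futures is $g\,d\hm$, and almost every past uses only letters of $\A_0$. We define the probability measure $m_H$ by
\begin{equation}\label{mH}c_H\,m_H(\varphi)=\int\Phi_{-\rho}\,d\hm_H=\int\int_0^{t^-(\omega)}\varphi(S_u\pi\omega)\,e^{\rho u}\,du\;e^{\rho\zeta(\omega)}d\hm_H(\omega).\end{equation}
The normalising constant satisfies $0<c_H\leq C$ by Lemmas \ref{moment} and \ref{holder}.

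\begin{prop}\label{laplace}The integral $\widehat\Gamma(s)$ converges absolutely for $\re s>-\rho$. It extends analytically to the strip, apart from an at most simple pole at $-\rho$, and $|\widehat\Gamma(s)|\leq C(1+|s|)^{K+2}$ for $|s+\rho|\geq\delta$. The residue is $m_H^*(\psi)m_H(\varphi)$, where $m_H^*$ is a measure with $0<m_H^*(1)\leq C$.\end{prop}

\begin{proof}A surviving orbit segment may lie within a single excursion. Otherwise it consists of the end of one excursion, then $n\geq0$ complete excursions with letters in $\A_0$, and then the beginning of another. Using $\tilde r^n=r^n+\zeta\circ\sigma^n-\zeta$ and the invariance of $\hm$, we obtain
\begin{equation}\label{series}\overline r\,\widehat\Gamma(s)=J(s)+\sum_{n\geq0}\int\Psi_s\cdot1_ne^{-sr^n}\cdot\Phi_s\circ\sigma^n\,d\hm.\end{equation}
The term $J(s)$ comes from the first case. It is analytic on the strip and bounded by $C\int Z(\omega_0)\,d\hm\leq C$. Next, since $\sum_ap_aZ(a)\leq C$,
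\begin{equation}\label{weights}\int Z(\omega_{-1})1_n|e^{-sr^n}|Z(\omega_n)\,d\hm\leq C\int(\LL_{\re s}^n1)\,Z(\omega_0)\,d\hm\leq C\lambda(\re s)^n.\end{equation}
This proves absolute convergence, and justifies (\ref{series}), for $\re s>-\rho$.

We now remove the dependence on the past. Let $h_s(x)$ be the conditional expectation of $\Psi_s$ given the future $x$. The conditional distributions of the past given $x$ and given $x'$ have a Radon--Nikodym derivative $\exp(O(\theta^{|x\wedge x'|}))$. So Lemma \ref{holder} gives $\|h_s\|_\theta\leq C(1+|s|)$.

Let $\Phi_s^{[j]}(\omega)=\Phi_s(y^0\omega_{-j}\cdots\omega_{-1},x)$ and $\Phi_s^{(j)}=\Phi_s^{[j]}-\Phi_s^{[j-1]}$, with $\Phi_s^{[-1]}=0$. Then $\Phi_s=\sum_{j\geq0}\Phi_s^{(j)}$ and $|\Phi_s^{(j)}|\leq C(1+|s|)\theta^jZ(\omega_0)$. We substitute this expansion into (\ref{series}).

By (\ref{weights}), a term with $j>n$ is bounded on the whole strip by $C(1+|s|)\theta^{j-n/2}$. These terms therefore have an analytic sum of size $O(1+|s|)$. If $j\leq n$ then $\Phi_s^{(j)}\circ\sigma^n$ depends only on $\sigma^{n-j}x$. The corresponding term equals $B_{s,j}(\LL_s^{n-j}h_s)$, where
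\begin{equation}\nonumber B_{s,j}(h)=\int h\,1_je^{-sr^j}\,\Phi_s^{(j)}\circ\sigma^j\,d\hm,\qquad|B_{s,j}(h)|\leq C(1+|s|)\theta^{j/2}\|h\|_\infty.\end{equation}
Writing $B_s=\sum_jB_{s,j}$, we conclude that $\overline r\,\widehat\Gamma(s)-B_s(\mathcal{R}_sh_s)$ is analytic on the strip and of size $O(1+|s|)$. Both $B_s$ and $h_s$ are analytic in $s$. So Proposition \ref{resolvent} gives the extension and the bound, and shows that the residue is
\begin{equation}\nonumber \frac{\nu_{-\rho}(h_{-\rho})\,B_{-\rho}(g)}{\overline r\,|\lambda'(-\rho)|}.\end{equation}

By (\ref{limit}) and (\ref{mH}) we have $B_{-\rho}(g)=\sum_j\int\Phi_{-\rho}^{(j)}\,d\hm_H=c_Hm_H(\varphi)$. We set
\begin{equation}\nonumber m_H^*(\psi)=\frac{c_H\,\nu_{-\rho}(h_{-\rho})}{\overline r\,|\lambda'(-\rho)|}.\end{equation}
This is a positive linear functional of $\psi$, bounded by $C\|\psi\|_\infty$. It is non-zero, because for $\psi=1$ we have $\Psi_{-\rho}(\omega)\geq c$ whenever $\omega_{-1}\in\A_0$.\end{proof}

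We now prove Theorem \ref{main}.

\begin{proof}By scaling, adding constants and using bilinearity, we may assume that $\psi\geq0$, that $\varphi\geq1$, and that $\varphi$ has Lipschitz constant at most $1$. An observable is continuous along orbits, so $e^{-t}\varphi\circ S_t$ is non-increasing in $t$. Hence so is $e^{-t}\Gamma(t)$.

Let $k\geq0$ be a smooth function supported in $[0,1]$ with integral $1$, and let $\widehat k$ be its Laplace transform. For $0<\varepsilon\leq1\leq t$ we have
\begin{equation}\nonumber \Gamma_\varepsilon(t):=\int\Gamma(t-\varepsilon u)k(u)\,du=\frac1{2\pi i}\int_{\re s=-\rho+\delta}e^{st}\,\widehat\Gamma(s)\widehat k(\varepsilon s)\,ds.\end{equation}
On the strip $|\widehat k(\varepsilon s)|\leq C(1+\varepsilon|s|)^{-K-4}$, and $\widehat k(-\varepsilon\rho)=1+O(\varepsilon)$. By Proposition \ref{laplace} we may move the contour to $\re s=-\rho-\delta$, which gives
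\begin{equation}\nonumber e^{\rho t}\Gamma_\varepsilon(t)=m_H^*(\psi)m_H(\varphi)+O\big(\varepsilon+\varepsilon^{-K-3}e^{-\delta t}\big).\end{equation}
By monotonicity, $e^{-\varepsilon}\Gamma_\varepsilon(t+\varepsilon)\leq\Gamma(t)\leq e^{\varepsilon}\Gamma_\varepsilon(t)$. Taking $\varepsilon=e^{-\delta t/(K+4)}$ proves the estimate for $t\geq1$, with the rate $\delta/(K+4)$. For $t\leq1$ it is trivial.

The case $\psi=\varphi=1$ shows that the escape rate exists and equals $\rho$. The bounds on $\rho$ were obtained with (\ref{rho}).

Finally, (\ref{limit}) gives $\sigma_*(1_1e^{\rho r}\hm_H)=\hm_H$. So the measure $\hm'=e^{\rho\zeta}\hm_H$ satisfies $\sigma_*(1_1e^{\rho\tilde r}\hm')=\hm'$. This says that the measure $e^{\rho u}du\,d\hm'$ on $\{0\leq u<t^-(\omega)\}$ matches up under the identification of $(\omega,\tilde r(\omega))$ with $(\sigma\omega,0)$ for $\omega_0\in\A_0$. Flowing for time $t$ and discarding the mass which escapes therefore replaces the density $e^{\rho u}$ by $e^{\rho(u-t)}$. By (\ref{mH}), $m_H$ is conditionally invariant.\end{proof}

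\begin{remark}The hole was not treated as a small perturbation in Theorem \ref{dolg}. Its size matters for the construction of the horseshoe, for Lemmas \ref{moment} and \ref{holder}, and in (\ref{rho}), where the escape rate must be smaller than the decay rate of the return times. We make no claim about large holes.\end{remark}

\section{Proof of Theorem \ref{small}}

We need one geometric estimate, which says that quick returns to a hole in the boundary are rare.

\begin{lemma}\label{returns}If $H$ is an arc then $\mu(\widetilde H\cap f^{-n}\widetilde H)\leq C\epsilon^2$ for all $n\geq1$.\end{lemma}

\begin{proof}Here $\widetilde H=H\times[-\pi/2,\pi/2]$. Let $W$ be a homogeneous unstable curve, and cut $f^jW$ into pieces as in the proof of Lemma \ref{moment}. The growth lemma \cite[Theorem 5.52]{CM} implies that the points of $W$ whose images lie within $\epsilon$ of an end of their piece form a set of length at most $C\epsilon$, uniformly in $W$ and $j\geq0$. By (B1) each piece meets $\widetilde H$ in a set of length at most $C\epsilon$. Comparing this set with the ends of the piece, by means of (B4), we find that $W\cap f^{-j}\widetilde H$ has length at most $C\epsilon$.

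Now fix $\xi\in H$. The image under $f$ of $\{\xi\}\times(-\pi/2,\pi/2)$ is a union of boundedly many unstable curves. If $(\xi_1,\vartheta_1)=f(\xi,\vartheta)$ then $\tau|d\vartheta|=\cos\vartheta_1|d\xi_1|$. So in the strips of index $k$ the image of the measure $d\vartheta$ has density at most $Ck^{-2}$. Applying the previous estimate with $j=n-1$ and summing over $k$, we see that $\{\vartheta:f^n(\xi,\vartheta)\in\widetilde H\}$ has measure at most $C\epsilon$. Integrating over $\xi\in H$ completes the proof.\end{proof}

We now prove Theorem \ref{small}.

\begin{proof}Let $\delta$ be as in Theorem \ref{main} and put $t_1=3|\log\epsilon|/\delta$. We have $\rho\leq C\epsilon$ and $m\{T\leq t_1\}\leq C\epsilon t_1$. Applying Theorem \ref{main} with $\psi=1$ at time $t_1$, and using the invariance of $m$, gives
\begin{equation}\nonumber m_H^*(1)\,m_H(\varphi)=m(\varphi)+O(\epsilon t_1)\|\varphi\|_{\Lip}.\end{equation}
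In particular $m_H^*(1)=1+O(\epsilon t_1)$, and the estimate for $m_H$ follows. The estimate for $m\{T>t\}$ follows from Theorem \ref{main} when $t\geq t_1$. When $t\leq t_1$ it holds because both $m\{T>t\}$ and $e^{-\rho t}$ are $1+O(\epsilon t_1)$.

Suppose now that $H$ is an arc. We compute the mass which escapes between the times $t_1$ and $2t_1$ in two ways. By Theorem \ref{main},
\begin{align*}m\{t_1<T\leq2t_1\}&=m_H^*(1)(e^{-\rho t_1}-e^{-2\rho t_1})+O(\epsilon^3)\\&=\rho t_1(1+O(\epsilon t_1))+O(\epsilon^3).\end{align*}
On the other hand, we may parametrise an escaping orbit by its escape time $t$ and its collision in $\widetilde H$. This gives
\begin{equation}\nonumber m\{t_1<T\leq2t_1\}=\frac{|\partial Q|}{\pi|Q|}\int_{t_1}^{2t_1}\mu(\widetilde H_t)\,dt,\end{equation}
where $\widetilde H_t$ is the set of points of $\widetilde H$ which have not visited $H$ during the preceding time $t$. That time contains at most $2t_1/\tau_{\min}$ collisions. So Lemma \ref{returns} gives $\mu(\widetilde H_t)=|H|/|\partial Q|+O(\epsilon^2t_1)$. Comparing the two expressions, we obtain
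\begin{equation}\nonumber \rho=\frac{|H|}{\pi|Q|}+O(\epsilon^2t_1).\end{equation}
Since $|H|\asymp\epsilon$, this completes the proof.\end{proof}

\end{document}
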